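# Pseudo-Anosov flows represent every top-dimensional face of the Thurston norm ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every top-dimensional face of the Thurston norm ball of a closed oriented hyperbolic 3-manifold is dynamically represented by a quasigeodesic pseudo-Anosov flow. This extends the existence part of Fried's theorem from fibered faces to all top-dimensional faces. The proof does not use the unfinished Gabai–Mosher construction. It therefore also proves that every such manifold with positive first Betti number carries a pseudo-Anosov flow.

## 1. Introduction

Let $M$ be a closed oriented hyperbolic 3-manifold, with Thurston norm $\|\cdot\|$ on $H_2(M;\mathbb R)$. For a flow $\Psi$ on $M$, let $\mathcal C(\Psi)$ be the cone of classes that intersect every closed orbit nonnegatively. The flow *dynamically represents* a face $\mathsf F$ of the norm ball if $\mathcal C(\Psi)$ is the closed cone over $\mathsf F$.

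**Previous results.**

- Fried [Fri] proved that every fibered face is dynamically represented by a pseudo-Anosov flow.
- Mosher [M1] gave conditions under which a given pseudo-Anosov flow represents a face, and showed that some condition is needed. Landry–Minsky–Taylor [LMT] and Huang [H] developed this theory for flows without perfect fits.
- Parlak [P] showed that a non-fibered face can be represented by inequivalent flows. She records as open the question, arising from Mosher's work, of whether a representing flow always exists.
- Gabai and Mosher outlined a construction of pseudo-Anosov flows when $b_1(M)>0$, but it was never completed ([M2]; see [LT] for recent progress). That construction is designed to put one prescribed class in $\mathcal C(\Psi)$, rather than a whole face.
- Frankel and Landry [FL] proved that every quasigeodesic flow yields a pseudo-Anosov flow. They suggest this as a route to existence, but note that it is currently circular: the quasigeodesic flows of [FM] come from the Gabai–Mosher construction.

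**What is new.**

**Theorem A.** *Every top-dimensional face of the Thurston norm ball of a closed oriented hyperbolic 3-manifold is dynamically represented by a quasigeodesic pseudo-Anosov flow.*

With Mosher's theorem (Q5) below, this immediately gives the following.

**Corollary B.** *If $b_1(M)>0$, then $M$ carries a quasigeodesic pseudo-Anosov flow. There are finitely many such flows $\Psi_i$ such that every integral class is represented by a surface almost transverse to one of them, and $\|\cdot\|=\max_i(-e_{\Psi_i})$, where $e_{\Psi_i}$ is the Euler class.*

For closed hyperbolic manifolds, this proves Mosher's conjecture that finitely many pseudo-Anosov flows compute the norm (see [FL, §1]). We make no claim about representing lower-dimensional faces exactly, or about transversality to a prescribed foliation.

**Method.** Gluing quasigeodesic flows can create orbits that double back. Sections 3–5 prevent this by applying [FL] at every stage of a sutured hierarchy, inside an auxiliary closed manifold. Section 6 assembles a quasigeodesic flow $X$ on $M$ from flows on the Agol–Zhang guts of the face. Section 7 deforms $X$, separately for each class $w$ over the face, to a flow on which $w$ is nonnegative. A fixed point index transfers all these inequalities to one pseudo-Anosov flow.

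The analysis of shadows follows ideas of Cooper–Long–Reid, Fenley and [LMT]. Capping sutures with products is borrowed from Kronheimer–Mrowka, making curves geodesic from Handel–Miller theory, and persistence of orbits from Nielsen theory.

## 2. Conventions and quoted results

A *flow* is an oriented one-dimensional $C^0$ foliation with a continuous parametrization, whose choice will not matter. A flow on a sutured manifold enters through $R_-$, exits through $R_+$, and fibers each suture annulus by intervals. Its *crossing map* $f:\Omega\to R_+$ is defined on the open set $\Omega\subset R_-$ of points whose orbits exit. A flow is *quasigeodesic* if its lifted orbit segments are uniform quasigeodesics.

A *multicurve* is a finite disjoint union of homotopically nontrivial simple closed curves, possibly parallel or peripheral. A sutured manifold is *admissible* if it is connected and taut, has no toral sutures, has $R_\pm\ne\emptyset$, and has no $\mathbb Z^2$ in its fundamental group.

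We use the following results. We cite [FL] and [AZ] in their arXiv versions.

**(Q1) Thurston, Bonahon** (see [Mor], [Bo]). An admissible manifold has hyperbolic fundamental group, and all its finitely generated subgroups are quasiconvex. A closed Haken manifold without $\mathbb Z^2$ subgroups is hyperbolic. In a closed hyperbolic manifold, a two-sided embedded incompressible surface is quasi-Fuchsian unless it is a fiber or semifiber.

**(Q2) Gabai** ([G1, Theorem 4.2], [G2, Lemmas 0.4 and 0.7]). Call a decomposing surface *groomed* if it meets each component of $R_\pm$ in arcs, or in parallel, coherently oriented, nonseparating circles. An admissible $N$ has a hierarchy of taut decompositions, ending in a product, along connected incompressible groomed surfaces with nonempty boundary. Every nonzero class in $H_2(N,\partial N)$ contains an incompressible groomed surface giving a taut decomposition. Discarding components of this surface preserves tautness.

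**(Q3) Calegari, Frankel, Frankel–Landry.** Let $X$ be a quasigeodesic flow on a closed hyperbolic 3-manifold. Its lifted orbit space is a plane $P$, which compactifies equivariantly to a disc $\overline P$. The endpoint maps $e^\pm:P\to S^2_\infty$ extend continuously to $\overline P$ and restrict to the same map $e$ on $\partial\overline P$ ([Ca], [Fra]).

Moreover, there is a quasigeodesic pseudo-Anosov flow $\Psi$, a *straightening* of $X$, with the following property. Each lifted orbit of $\Psi$ has the same ordered endpoints $(\xi^-,\xi^+)$ as a lifted orbit of $X$, and two points of $e^{-1}(\xi^+)$ separate two points of $e^{-1}(\xi^-)$ in $\partial\overline P$. This is [FL, Theorem 1.1] together with the definition of the linked subset appearing there.

**(Q4) Agol–Zhang** ([AZ, Theorem 1.2 and §3]). Let $z\in H_2(M;\mathbb Z)$ be primitive. Let $\Sigma$ be a maximal union of disjoint nonparallel norm-minimizing representatives of $z$. Cut $M$ along $\Sigma$, and then along a maximal family of disjoint nonparallel product annuli. The non-product pieces are the *guts*.

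Each guts piece is reduced (its product annuli are parallel to sutures) and horizontally prime (its horizontal surfaces are parallel to $R_+$ or $R_-$). Each component of $M-\Sigma$ contains at most one guts piece. Primitive classes over the same open face have ambient isotopic guts. In particular, each such class has a norm-minimizing representative disjoint from the guts of $z$.

**(Q5) Mosher** [M1]. If $\Psi$ is pseudo-Anosov on $M$, every integral $w\in\mathcal C(\Psi)$ is represented by an almost transverse surface, and $\|w\|=-e_\Psi(w)$.

We also use characteristic submanifold theory, the bigon criterion and Alexander method [FaM], and Waldhausen's theorem that homotopic essential surfaces are isotopic [W]. Recall from [BM] that the orbit space $\mathcal O$ of a pseudo-Anosov flow is a plane with two transverse singular foliations by properly embedded leaves. A stable and an unstable leaf meet at most once. A nontrivial leaf stabilizer is cyclic and fixes a unique point of the leaf, where a power of it acts as a saddle.

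**Standard solid tori.** A non-product taut sutured solid torus with sutures is the mapping torus of a rotation of a $4p$-gon, $p\ge2$. The sides lie in turn in $R_-$, a suture, $R_+$, a suture, and so on. Given an orientation of the core, its *standard flow* combines a $p$-pronged saddle on the polygon with unit speed along the core. Each annulus of $R_-$ (respectively $R_+$) contains one *prong curve*, whose points converge to the core in forward (respectively backward) time. All other points of $R_-$ exit through an adjacent annulus of $R_+$.

## 3. Hairpins

Let $N$ be admissible or closed hyperbolic, and let $S\subset N$ be a properly embedded cooriented incompressible surface. In the closed case, assume its components are quasi-Fuchsian. The components of its preimage in $\widetilde N$ are *walls*. They cut $\widetilde N$ into *blocks*, which form a tree.

Walls and blocks are uniformly quasiconvex and locally finite. Write $\Lambda$ for limit sets. We use three standard facts.

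1. At most $m=m(N,S)$ walls share a limit point. So if $a\ne1$ fixes a point of $\Lambda(W)$, a power of $a$ preserves $W$.
2. If sequences on opposite sides of $W$ converge to the same ideal point, that point lies in $\Lambda(W)$.
3. Quasiconvex subgroups satisfy $\Lambda(A)\cap\Lambda(B)=\Lambda(A\cap B)$.

Consider a compact family of flows on $N$. Let $\mathcal P$ be a $\pi_1N$-invariant set of lifted orbit segments, closed under taking subsegments, that cross walls only positively. The walls cut each segment into *pieces*. A *hairpin* is a sequence $\alpha_n\in\mathcal P$ such that:

- all $\alpha_n$ cross exactly the same walls $W_1,\dots,W_k$, with $k\ge1$;
- both endpoints converge to one ideal point $\xi$;
- the first and last pieces meet a fixed compact set.

Then $\xi\in\Lambda(W_i)$ for all $i$, and $k\le m$. We write $x_i^n=\alpha_n\cap W_i$.

**Lemma 1.** *If the pieces are uniform quasigeodesics and there is no hairpin, then the members of $\mathcal P$ are uniform quasigeodesics.*

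*Proof.* We first show that each segment lies within a uniform distance $D$ of the geodesic joining its endpoints. Otherwise, after translation, there are segments $\alpha_n$ through points $q_n$ of a compact set, with both endpoints converging to one ideal point $\xi$.

Pass to a subsequence so that, for each $i$, the $i$-th wall crossed after $q_n$ is absent, is constant, or leaves every compact set. Each constant wall has $\xi$ as a limit point, so there are at most $m$ of them. Truncate $\alpha_n$ at the first wall that leaves every compact set, if there is one. The new endpoint still tends to $\xi$, because that wall is quasiconvex and meets the geodesic from $q_n$ to the old endpoint. Do the same in backward time.

Now the $\alpha_n$ cross a fixed list of walls. We may assume each piece either meets a fixed compact set or leaves every compact set. If one endpoint of a piece of the second kind tends to $\xi$, so does the other. Discard such pieces successively from both ends. The piece through $q_n$ remains. It cannot remain alone, since it is a uniform quasigeodesic. We have found a hairpin, a contradiction.

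It follows that a segment with endpoints at distance at most $r$ has diameter at most $r+2D$. It has boundedly many pieces, so its duration is bounded by some $T(r)$. A segment with endpoints at distance $d$ is covered by at most $d+2$ balls of radius $D+1$. Its duration is therefore at most $(d+2)T(2D+2)$. ∎

## 4. Tame flows and gluing

Below, $\widetilde R_\pm$ denotes a component of the preimage of $R_\pm$ in the universal cover.

**Definition.** A quasigeodesic flow on an admissible manifold is *tame* if the following hold.

**(T1)** For all $\widetilde R_-$ and $\widetilde R_+$, the set of points of $\widetilde R_-$ that flow to $\widetilde R_+$ is connected or empty.

**(T2)** There are multicurves $C_-\subset\operatorname{int}R_--\Omega$ and $C_+\subset\operatorname{int}R_+-f(\Omega)$ with the following property. Suppose orbit segments meet a fixed compact set, end at points $x_n\in\widetilde R_+$, and have initial points converging to $\xi\in\Lambda(\widetilde R_+)$. Then, along a subsequence, $d(x_n,\tilde c)\to0$ for a lift $\tilde c\subset\widetilde R_+$ of a component of $C_+$ having $\xi$ as an endpoint. The same holds for $C_-$ with time reversed.

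Product flows are tame.

**Proposition 2.** *Let $N\rightsquigarrow N'$ be a taut decomposition of an admissible manifold along an incompressible surface $S$. Suppose every component of $N'$ is admissible and has a tame flow. Then $N$ has a quasigeodesic flow positively transverse to $S$.*

*Proof.* Write $R_\pm=R_\pm(N')$, and let $S_\pm\subset R_\pm$ be the copies of $S$. Take $S$ transverse to an interval fibration of the sutures of $N$. As usual, $N$ is the union of $N'$ and a compatibly fibered neighborhood of the branched surface $S\cup R_+(N)\cup R_-(N)$.

Isotope the tame flow to agree with the fibers along the sutures of $N'$, and extend it by the fibers. Apart from bounded initial and final segments, which we discard, orbits are concatenations of orbits of $N'$ under the identification $S_+\to S_-$. We remain free to move the tame flow by isotopies supported near $\operatorname{int}R_+$ or near $\operatorname{int}R_-$.

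*Positioning finitely many curves.* Choose a compact subsurface $K\subset\Omega$ into which every simple curve of $\Omega$ that is nontrivial in $R_-$ can be isotoped in $R_-$. A large member of an exhaustion will do.

Call a curve in $R_+$ *good* if it forms no bigon with the frontier of $S_+$, and lies in $\operatorname{int}S_+$ whenever it is isotopic into $S_+$. Call a curve in $R_-$ *good* if it forms no bigon with $\partial K\cup C_-$, and lies in $\operatorname{int}K$ whenever it is isotopic into $K$. Intersections are taken to be transverse.

A curve disjoint from a good multicurve can be made good without moving that multicurve. Indeed, an innermost bigon contains no arc of a good curve, so bigons can be removed. After that, a curve isotopic into the subsurface can be pushed into it across an annulus meeting the good multicurve only in core curves. We stop just before the first such core curve, if there is one.

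Start with $D_0=C_+$. Given $D_i\subset R_+$, proceed as follows.

1. Move the flow near $R_+$, fixing the earlier $D_j$, so that $D_i$ becomes good.
2. Let $E_i\subset S_-$ correspond to the components of $D_i$ contained in $S_+$.
3. Move the flow near $R_-$, fixing the earlier $E_j$, so that $E_i$ becomes good.
4. Let $D_{i+1}$ be the image under $f$ of the components of $E_i$ contained in $K$.

The $D_i$ are mutually disjoint, as are the $E_i$, because $f$ is injective and its image misses $C_+$. A lift of a curve of $E_i$ has its endpoints in the limit sets of $i+1$ walls. So the process stops.

*There is no hairpin.* Suppose there is one. By (T2), along a subsequence $x_1^n$ approaches a lift $\tilde c_1$ of a curve of $D_0$ with endpoint $\xi$. Choose $a\ne1$ preserving $\tilde c_1$ and all the $W_i$. Since $a$ preserves $W_1$, the curve $c_1$ is isotopic into $S_+$. Being good, it lies there, so $\tilde c_1\subset W_1$.

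Suppose inductively that $i<k$ and that $x_i^n$ approaches an $a$-invariant lift $\tilde c_i\subset W_i$ of a curve of $E_{i-1}$. Let $\widetilde R_-\supset W_i$ and $\widetilde R_+\supset W_{i+1}$ be the relevant horizontal faces of the next block. The set in (T1) is nonempty, connected and $a$-invariant. Thus $c_i$ is isotopic into $\Omega$, and so it lies in $K$.

Therefore $x_{i+1}^n$ approaches $\tilde c_{i+1}=f(\tilde c_i)$. As before, $c_{i+1}$ lies in $S_+$ and $\tilde c_{i+1}\subset W_{i+1}$.

Finally, by (T2), a subsequence of $x_k^n$ also approaches a lift, with endpoint $\xi$, of a curve $c_-\subset C_-$. Then $c_k$ and $c_-$ are isotopic, so goodness makes them disjoint. Their lifts are a positive distance apart, a contradiction. Lemma 1 completes the proof. ∎

## 5. From quasigeodesic flows to tame flows

Say that $u\in H^1(N)$ is *bounded below* on a flow if a continuous $u$-equivariant function $\widetilde N\to\mathbb R$ decreases by a uniformly bounded amount along orbit segments.

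**Proposition 3.** *Let $N$ be admissible, with a quasigeodesic flow. Suppose some $u\in H^1(N)$ is bounded below on the flow and is nonzero on every closed component of $R_\pm$. Then $N$ has a tame flow.*

If $R_\pm$ has no closed components, we can take $u=0$. For the proof we may assume that $N$ is not a product.

### Step 1. Caps and curves

To each suture attach a *cap* $Q\times I$ with the product flow, where $Q$ is a one-holed torus. The result $N^+$ is irreducible, has no $\mathbb Z^2$ subgroup, and is not an $I$-bundle. Its boundary components are incompressible and have genus at least two. Its flow is quasigeodesic. Bi-infinite orbits lie in lifts of $N$, and distinct lifts of $N$ have disjoint limit sets.

On each component $R$ of $\partial N^+$ we find simple curves $c,c'$ that together fill $R$, each satisfying:

1. no power of it is a boundary component of an essential singular annulus in $N^+$;
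2. no lift of it has the same unordered endpoints as a bi-infinite orbit.

The characteristic submanifold meets $R$ in a proper subsurface. So there is a curve $b$ such that every curve crossing $b$ essentially satisfies (1). If $R$ meets a cap, let $d$ be a boundary curve of that cap in $R$. Otherwise, let $d$ be a simple curve with $u(d)\ne0$. Choose separating curves $c,c'$ that fill $R$ and cross both $b$ and $d$ essentially.

In the first case (2) holds, because the endpoints of a lift are separated by a lifted suture.

In the second case, apply a high power of the Dehn twist about $d$ to both curves. They still fill $R$ and cross $b$. Being separating, each crosses $d$ in both directions, so its geodesic representative now spirals many times around $d$ in both directions. With either orientation, $u$ drops by a large amount along a subarc of its lift. An orbit with the same endpoints would fellow travel that lift uniformly, contradicting the lower bound on $u$. So (2) holds.

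### Step 2. A closed manifold

Let $Z(c)$ be obtained from $R\times I$ by replacing $(\text{an annulus about }c)\times I$ with a solid torus $V$ whose two sutures each wind twice around the core. Give $V$ a standard flow, and use the product flow elsewhere. Identify both boundary components with $R$, and fix a hyperbolic metric on $R$.

In the universal cover of $Z(c)$, the product pieces and the lifts of $V$ form a tree. Two horizontal faces of a lift of $V$ share at most one suture. Hence two boundary planes meet at most one common product piece, and none if they cover the same boundary component. The intersection of their stabilizers is accordingly the group of a component of $R-c$, or is contained in a conjugate of $\langle c\rangle$. This gives:

> **(Z)** Suppose a geodesic in a boundary plane stays a bounded distance from a bi-infinite orbit or from another boundary plane. Then it crosses no lift of $c$. It covers $c$, unless it follows a plane over the opposite boundary component.

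Take $N^+$ and a mirror copy with reversed flow. Join each boundary component $R$ to its mirror through the two layers $Z(c)$ and $Z(c')$, with flow directions matching. This gives a closed Haken manifold $Y$ with a flow $X$. All the gluing surfaces define walls. Those between $Z(c)$ and $Z(c')$ are *middle* walls.

A *chain* is a nonempty sequence of consecutive walls along a geodesic of the dual tree, with a geodesic in each wall, consecutive ones being at bounded distance in the intervening block. At a finite end of the sequence, we require the geodesic to be at bounded distance from a bi-infinite orbit in the block beyond.

There are no chains. A geodesic of a chain in a middle wall would cross neither $c$ nor $c'$, by (Z), although these curves fill. So a chain has no middle wall. Then (Z) shows that its geodesics cover $c$ or $c'$. This contradicts (1) or (2) in the adjacent copy of $N^+$.

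A $\mathbb Z^2$ subgroup of $\pi_1Y$ could not fix a block. It would therefore contain a nontrivial element fixing a line in the tree, giving a chain. Hence $Y$ is hyperbolic. Its walls are quasi-Fuchsian, since its blocks do not cover $I$-bundles. We also obtain:

> **(A)** For each $K$, there is a bound on the duration of two $X$-orbit segments that lie on opposite sides of a wall and have Hausdorff distance at most $K$.

Indeed, such segments stay within $K$ of that wall, so they cross boundedly many walls. If their durations were unbounded, they would contain arbitrarily long fellow-traveling subsegments in two distinct blocks. Translating and taking limits would give two bi-infinite orbits in distinct blocks with the same endpoints. The walls between them would form a chain.

The first and last pieces of a hairpin would violate (A). So $X$ is quasigeodesic, by Lemma 1. Let $\Psi$ be a straightening of $X$.

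### Step 3. Making the walls transverse to $\Psi$

We begin with an observation. Suppose a properly embedded surface $W\subset\widetilde Y$ is transverse to $\Psi$, is cocompact under its stabilizer, and separates a lower side from an upper side, with orbits crossing upward. Its *shadow* $U\subset\mathcal O$ is the open set of orbits meeting it, and $W\to U$ is a homeomorphism. Write
$$\mathcal O-U=B^-\sqcup B^+$$
for the closed sets of orbits lying below and above $W$.

An orbit that comes sufficiently close to $W$ crosses it within unit time, forward or backward. So an orbit outside $B^-$ is eventually a definite distance from the lower side. Consequently **$B^-$ is a union of stable leaves**. Likewise, **$B^+$ is a union of unstable leaves**. In particular, the components of $U$ are simply connected.

Now let $W$ be a wall. A *companion* of a lifted $\Psi$-orbit is a lifted $X$-orbit with the same ordered endpoints. Companions exist by (Q3), and lie within a uniform Hausdorff distance $K$.

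Let $A^+_W$ be the set of $y\in\widetilde Y$ such that some companion of the orbit of $y$ has a point within $K$ of $y$ that is on or above $W$. Define $A^-_W$ using “on or below”. These sets are closed and cover $\widetilde Y$. By (A), there is $L$ such that
$$y\in A_W^+,\ t\ge L\quad\Longrightarrow\quad\Psi_t(y)\notin A_W^-.$$

Choose continuous functions $\theta_W:\widetilde Y\to[0,1]$, equivariantly in $W$, equal to $0$ on $A_W^-$ and to $1$ on $\Psi_L(A_W^+)$. If $\theta_W(y)>0$, then $\theta_W(\Psi_ty)=1$ for all $t\ge2L$. Set
$$\Theta_W(y)=\frac1{6L}\int_{-3L}^{3L}\theta_W(\Psi_ty)\,dt.$$
Its derivative along the flow is $(\theta_W(\Psi_{3L}y)-\theta_W(\Psi_{-3L}y))/6L$. This is nonnegative, and it is positive wherever $1/3<\Theta_W<2/3$. Also, $\Theta_W=0$ far below $W$ and $\Theta_W=1$ far above $W$.

Let $\tau_W(y)$ be the time at which the orbit of $y$ meets $\Theta_W^{-1}(1/2)$. Put $\tau_W=+\infty$ if the orbit stays below this level and $\tau_W=-\infty$ if it stays above. This function is continuous into $[-\infty,\infty]$.

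We next make the level sets for different walls disjoint. Write $W\le W'$ if a directed path in the tree leads from $W$ to $W'$, and let $d(W,W')$ be its length. If $\tau_W(y)$ is finite, every companion of the orbit of $y$ crosses $W$. So the walls with $\tau_W(y)$ finite are linearly ordered.

For $W\le W'$ we have $A^+_{W'}\subset A^+_W$, and each level set lies uniformly near its wall. Hence there are $\varepsilon,C>0$ such that
$$\tau_{W'}\ge\tau_W+2\varepsilon\,d(W,W')-C$$
wherever $\tau_W$ is finite. There define
$$\tau'_W=\min_{W'\ge W}\bigl(\tau_{W'}-\varepsilon\,d(W,W')\bigr).$$
Locally only finitely many terms matter. So $\tau'_W$ is continuous and differs boundedly from $\tau_W$. Moreover, $\tau'_W\le\tau'_{W'}-\varepsilon$ when $W<W'$ and both are finite.

The sets $W^*=\{\tau'_W=0\}$ thus form an equivariant family of disjoint transverse surfaces, each lying a bounded distance from its wall. By the opening observation, their components are planes.

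Let $H=\operatorname{Stab}(W)$. Each component of the closed surface $W^*/H$ is incompressible in $\widetilde Y/H\cong R\times\mathbb R$, so it is isotopic to a level surface. At least one component is cooriented toward the upper end. Choose one such component for each gluing surface. Their images in $Y$ are disjoint, embedded, and homotopic to the gluing surfaces with their coorientations. By Waldhausen's theorem, after an isotopy **$\Psi$ is positively transverse to all the walls**.

### Step 4. Three properties of shadows

Let $W<W'$ be walls with shadows $U,U'$.

**(a) The intersection $U\cap U'$ is connected or empty.**

By Mayer–Vietoris it suffices to show $H_1(U\cup U')=0$. We show that every $p\notin U\cup U'$ lies on a proper ray missing $U\cup U'$.

If $p$ lies below $W$, use its stable leaf. If it lies above $W'$, use its unstable leaf. Otherwise $p$ lies between the walls, so its unstable leaf misses $U$ and its stable leaf misses $U'$. The connected set $U$ lies in one complementary sector of the unstable leaf. That sector contains only one stable prong at $p$. Any other stable prong is the required ray.

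For the next two properties, a *frontier leaf* of $U$ is a stable leaf in $B^-$ or an unstable leaf in $B^+$ that meets $\overline U$. Frontier leaves are disjoint. They are also locally finite: of three leaves of one foliation crossing a product rectangle, one separates the other two, whereas $U$ is connected.

**(b) If a noncyclic group preserves both $W$ and $W'$, then $U\cap U'\ne\emptyset$.**

For a frontier leaf $\ell$, let $D_\ell$ be the complement of the component of $\mathcal O-\ell$ containing $U$. These closed sets are disjoint and locally finite. Their common complement is connected, contains $U$, and misses the frontier of $U$. So it equals $U$.

If $U'$ missed $U$, it would lie in a single $D_\ell$. The group would then preserve $\ell$, which is impossible.

**(c)** *Suppose orbit segments in a block just below $W$ start at $y_n\to y$, end at $x_n\in W$, and have durations tending to infinity. Then $d(x_n,\tilde c)\to0$ for a line $\tilde c\subset W$ of the following form: its shadow is an open unstable prong of a periodic orbit $q$ in that block, and $q$ is fixed by a nontrivial element of $H=\operatorname{Stab}(W)$.*

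Let $p_n\to p$ be the corresponding points of $\mathcal O$. Then $p\in B^-\cap\overline U$, so its stable leaf $\ell$ is a frontier leaf. By quasiconvexity, the forward ray from $y$ stays near $W$. Thus infinitely many elements of $H$ move $\ell$ to meet a fixed compact subset of $\mathcal O$. By local finiteness, some $a\in H-\{1\}$ preserves $\ell$.

Let $q\in\ell$ be its fixed point. Its orbit lies in the same block as the ray. Replace $a$ by a power fixing all prongs. Let $v$ be the open unstable prong at $q$ in the sector of $\mathcal O-\ell$ containing $U$.

For large $n$, the stable leaf of $p_n$ meets $v$ at a point $q_n$, and $q_n\to q$. The point $q_n$ lies in neither $B^-$ nor $B^+$, so it lies in $U$. In fact $v\subset U$: a stable leaf in $B^-$ crossing $v$ would separate two $\langle a\rangle$-translates of $q_n$.

Apply powers of $a$ that move $q_n$ into a fixed compact subarc of $v$. These contract the stable direction, so the translates of $p_n$ approach that subarc. Since $W\to U$ is a homeomorphism, (c) follows, with $\tilde c$ the line over $v$.

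The lines of the form in (c) are mutually disjoint. There are finitely many modulo $H$, because each $q$ lies on a frontier leaf and its orbit stays uniformly near $W$. They therefore project to a multicurve $C_+\subset R_+(N^+)$. Backward orbits from $C_+$ never leave $N^+$. Define $C_-$ symmetrically.

### Step 5. Removing the caps

The fundamental group of a cap preserves a lower and an upper wall. By (a) and (b), it preserves a nonempty connected set of orbits joining them. So the bottoms of the caps can be isotoped, disjointly, into the domain of the crossing map of $N^+$.

Flowing their boundaries across $N^+$ gives annuli properly homotopic to the sutures of $N$, hence isotopic to them. After this isotopy, $\Psi$ restricts to a quasigeodesic flow on $N$. The curves $C_\pm$ miss the caps, since all orbits in the caps cross $N^+$.

Property (T1) follows from (a). Indeed, a lift of $N$ meets each adjacent wall in a connected set, and each boundary line of a face $\widetilde R_-$ separates its wall and flows entirely to a single wall.

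For (T2), take segments as in its statement, and let $W\supset\widetilde R_+$. Since their initial points tend to $\xi\in\Lambda(W)$, we can choose points $y_n\to\xi$ on them, before they reach the fixed compact set, at bounded distance from $W$. Translate $y_n$ into a compact set using $H$, pass to a subsequence, and apply (c).

We obtain lifts $\tilde c_n$ of a curve of $C_+$ with $d(x_n,\tilde c_n)\to0$ and $d(y_n,\tilde c_n)$ bounded. By quasiconvexity, $\tilde c_n$ meets a fixed compact set. So along a subsequence it is a constant line with endpoint $\xi$, and this line lies in $\widetilde R_+$. The argument for $C_-$ is the same. Proposition 3 is proved. ∎

**Theorem 4.** *Every admissible sutured manifold has a tame flow.*

*Proof.* Decomposing along a groomed surface without closed components creates no new closed component of $R_\pm$. So if $R_\pm(N)$ has no closed component, neither does any stage of a hierarchy from (Q2). Start with the product at the end, and apply Propositions 2 and 3 alternately.

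In general, restriction from $H^1(N)$ to each closed component of $R_\pm$ is nonzero, by Poincaré duality. Choose an integral class nonzero on all of them. Represent it by a groomed surface as in (Q2), and discard closed components to obtain $S$. The dual class $u$ of $S$ is still nonzero on each closed component of $R_\pm$.

Decomposing along $S$ gives manifolds covered by the first case. Proposition 2 gives a quasigeodesic flow on $N$ on which $u$ is bounded below. Apply Proposition 3. ∎

## 6. A quasigeodesic flow associated to a face

Fix a top-dimensional face $\mathsf F$. For fibered faces, Theorem A is Fried's theorem, since suspension flows are quasigeodesic. So assume $\mathsf F$ is not fibered.

Choose a primitive class over its interior and take $\Sigma$ as in (Q4). Let $N$ be $M$ cut along $\Sigma$, and identify $\Sigma$ with $\partial_-N$. From the maximal family of product annuli, delete those with product pieces on both sides. Call a guts piece *large* if it is not a solid torus. A solid torus guts piece is adjacent only to product pieces, by (Q4) and atoroidality.

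**Lemma 5.** *If $G$ is large, then $R_\pm(G)$ has no annular component.*

*Proof.* Suppose $A\subset R_+(G)$ is one. Push the union of $A$ and its two adjacent sutures into $G$, obtaining an annulus $A'$ with boundary in $R_-(G)$. In $R_-(G)$, replace the two collars cut off by $\partial A'$ with $A'$ and a parallel copy of $A$.

This creates no torus, since $G$ has no torus boundary component. The result has the homology class and Euler characteristic of $R_-(G)$, and is a horizontal surface. The region below it consists of a product and a solid torus with four longitudinal sutures, so it is not a product. Horizontal primeness makes this region all of $G$, up to a collar. Reducedness then makes $G$ a solid torus, a contradiction. The case of $R_-$ is symmetric. ∎

Put a flow on $N$ as follows, matching the flows along the annuli.

- On large guts pieces, use tame flows from Theorem 4. Let $C_\pm$ be the unions of their multicurves.
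- On solid torus guts pieces, use standard flows. Orient the cores so that cores homotopic to powers of the same closed geodesic run along it in the same direction.
- On product pieces, use product flows.

Cut $N$ along the sutures of the large pieces, and along the cores of the solid tori together with the orbits through their prong curves. Call the resulting open regions *chambers*. Each is a large piece without its sutures, or a *product chamber*, meaning a product piece enlarged by collars.

The cuts meet $\partial_\pm N$ in multicurves $J_\pm$. By Lemma 5, their complementary regions have negative Euler characteristic. Choose a hyperbolic metric on $\Sigma$ in which $J_-$ is geodesic. Isotope the tame flows so that each component of $C_-$ misses its geodesic representative.

Two facts describe passage through $N$.

**(N1)** A closed geodesic of $\Sigma$ with a power homotopic in $N$ into $\partial_+N$ is a component of $J_-$ or lies in a product chamber. This follows from the enclosing property of the characteristic submanifold and the maximality of the product annuli.

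**(N2)** Let $\ell$ be a lift of a simple geodesic as in (N1). Points sufficiently near $\ell$ flow across $\widetilde N$, except for points on a prong curve. They exit near a line with the same endpoints as $\ell$. That line covers a component of $J_+$ in the first case of (N1), and the $f$-image of the geodesic in the second. The exit distance to this line tends to zero if and only if the entry distance to $\ell$ does. This follows from continuity near a crossing annulus, and from the saddle model near a prong curve.

Let $\mu_+^0$ consist of $J_+$ and one curve, disjoint from $C_+\cup J_+$, in each isotopy class of $C_+$ not represented in $J_+$. Given $\mu_+^i$, carry it to $\Sigma$ by the original gluing and make it geodesic. Let $\mu_+^{i+1}$ be $\mu_+^0$ together with the $f$-images of those geodesics that lie in product chambers.

These multicurves increase and have no parallel components. So they stabilize to a multicurve $\mu_+$. Let $\mu\subset\Sigma$ be the corresponding geodesic multicurve.

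Call a homeomorphism $g:\partial_+N\to\Sigma$ a *straight gluing* if it is isotopic to the original gluing and $g(\mu_+)=\mu$. Straight gluings exist. Any two are joined by a path of straight gluings, since isotopic homeomorphisms carrying one multicurve to another are isotopic through such maps.

The curves $C_+$ lie in the interiors of one-sided collars $c\times[0,1]$ of components $c=c\times0$ of $\mu_+^0$. Choose these collars in the tops of the large pieces, with disjoint interiors. For $0<\delta\le1$, let $s_\delta$ be $(y,r)\mapsto(y,r^{1/\delta})$ on the collars and the identity elsewhere. It fixes $\mu_+$ and moves $C_+$ toward $\mu_+$ as $\delta\to0$.

Let $X(g,\delta)$ be the flow obtained by gluing with $g\circ s_\delta$. Inserting an isotopy to the original gluing in a collar of $\Sigma$, we regard it as a flow on $M$. Along paths of parameters, we choose these isotopies continuously.

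**Lemma 6.** *For every path $(g_t)_{t\in[0,1]}$ of straight gluings there is $\delta_0>0$ with the following property. For each $0<\delta_1\le\delta_0$, the flows $X(g_t,\delta)$ with $\delta\in[\delta_1,\delta_0]$ are uniformly quasigeodesic.*

*Proof.* Each orbit of $N$ stays in one guts or product piece, so Lemma 1 applies with walls the lifts of $\Sigma$. Suppose there is a hairpin. After passing to a subsequence, its first and last pieces lie in fixed lifts of guts pieces.

If the first lies in a large piece, then $\xi$ is a limit point of its exit face, by fact 3 of Section 3. By (T2), its exit points approach a lift of $C_+$ with endpoint $\xi$. If it lies in a solid torus, then $\xi$ is the negative endpoint of the core, and its exit points approach a prong curve.

In either case, for large $n$, the point $x_1^n$ is near a lift $\ell_1$ of a component of $\mu$ with endpoint $\xi$. The bound on this distance tends to zero with $\delta_0$.

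A nontrivial element fixing $\xi$ preserves all the $W_i$. Let $\ell_i$ be its axis in $W_i$. Apply (N1), (N2) and the definition of $\mu_+$ successively. Each $\ell_i$ covers a component of $\mu$, and $x_i^n$ is near $\ell_i$. These estimates are uniform in $\delta$, because $s_\delta$ moves points toward $\mu_+$. Since $k\le m$, we may choose $\delta_0$ so that $d(x_k^n,\ell_k)$ is eventually less than half the distance from any component of $C_-$ to its geodesic representative.

By (T2), the last piece then cannot lie in a large guts piece. So it lies in a solid torus whose core has positive endpoint $\xi$, and $d(x_k^n,\ell_k)\to0$.

Applying (N2) backward, using $\delta\ge\delta_1$, gives $d(x_1^n,\ell_1)\to0$. But $g_ts_\delta(C_+)$ is uniformly separated from $\mu$. So the first piece also lies in a solid torus, whose core has negative endpoint $\xi$. This contradicts our orientation of the cores. ∎

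Fix a straight gluing $g_0$, and take $\delta_0$ from Lemma 6 for the constant path. Put
$$X=X(g_0,\delta_0),$$
and let $\Psi$ be a straightening of $X$. We show that $\Psi$ represents $\mathsf F$.

## 7. The flow represents the whole face

**Lemma 7.** *For each primitive class $w$ over the interior of $\mathsf F$, there is a straight gluing $g_w$ such that $w$ is nonnegative on all closed orbits of $X(g_w,\delta)$ that meet $\Sigma$, for every $\delta$.*

*Proof.* By (Q4), choose a norm-minimizing representative $T$ of $w$ missing the guts. Write $M=N\cup(\Sigma\times[0,1])$. The complement of the guts in $N$ is a product. So we may isotope $T$ to meet $N$ in essential vertical annuli. Let $T'=T\cap(\Sigma\times[0,1])$. Its components are $\pi_1$-injective, none is a disc or sphere, and $\chi(T')=\chi(T)$.

Make the lower boundaries of the annuli geodesic, and discard components of $J_-$. This gives a multicurve $E$ in the product chambers. The multicurves $f(E)$ and $\mu_+$ are in minimal position, apart from shared components, because within product chambers both are images of geodesics under $f$. By the Alexander method, there is a straight gluing $g_w$ that also makes $f(E)$ geodesic.

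Let $h:\widetilde M-\widetilde T\to\mathbb Z$ be a locally constant function increasing by one at each positive crossing of $\widetilde T$. Then
$$h(\gamma y)=h(y)+w\cdot\gamma.$$
Cut the lifted chambers along the orbits through $\widetilde E$, and call the results *cells*. The vertical annuli of $\widetilde T$ can be pushed into collars of the cell boundaries. Each cell therefore has a *height*, the value of $h$ away from these collars.

Use the gluing $g_w$. For a point $y$ of a wall off the lifts of $J_-\cup E\cup g_w(J_+\cup f(E))$, define
$$\kappa(y)=\text{height of the cell entered at }y\;-\;\text{height of the cell left at }y.$$
This descends to a function on $\Sigma$. It is unchanged if we glue by $g_ws_\delta$, since $s_\delta$ preserves the top of each cell.

The function $\kappa$ is the local degree of the projection $T'\to\Sigma$ after its boundary has been homotoped to geodesics. Indeed, before the homotopy the degree is $h(y,1)-h(y,0)$. The homotopy changes these two terms into the two heights above.

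We claim that $\kappa\ge0$. Straighten $T'\to\Sigma$ to a pleated map, collapsing annular components to geodesics. Comparing areas gives
$$\frac1{2\pi}\int_\Sigma|\kappa|\le-\chi(T)=\|w\|.\tag{1}$$

For a reverse estimate, place the boundary curves of $T'$ in general position, close to their geodesics. For a large integer $r$, stack $r$ plus the local degree many horizontal sheets over each complementary region. Join the stacks across the curves. At a curve in $\Sigma\times0$ let the lowest sheet end, and at a curve in $\Sigma\times1$ let the highest sheet end.

This produces an embedded surface with the same oriented boundary as $T'$, whose projection to $\Sigma$ is an orientation-preserving immersion. Adding the vertical annuli gives a closed surface without spheres, representing $w+r[\Sigma]$. Apply Gauss–Bonnet and let the curves tend to their geodesics:
$$\|w+r[\Sigma]\|\le\frac1{2\pi}\int_\Sigma(\kappa+r).$$
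The norm is linear over $\mathsf F$, and $\Sigma$ is norm-minimizing. Therefore
$$\|w\|\le\frac1{2\pi}\int_\Sigma\kappa.\tag{2}$$
Together, (1) and (2) prove $\kappa\ge0$.

Now let $\gamma$ be a closed orbit of $X(g_w,\delta)$ meeting $\Sigma$. Lift $j$ periods of it, and perturb the initial point so that all crossings avoid the exceptional geodesics. Cell heights do not decrease along the perturbed segment. Its last and first heights differ by $j(w\cdot\gamma)+O(1)$, with error independent of $j$. Hence $w\cdot\gamma\ge0$. ∎

The gluing $g_w$ depends on $w$. The next lemma lets us return to the single flow $\Psi$.

**Lemma 8.** *If $\gamma\in\pi_1M$ represents a closed orbit of $\Psi$, then some positive power of $\gamma$ has compact fixed set of nonzero total index in the orbit space $P$ of $X$.*

*Proof.* Let $\gamma^\pm\in S^2_\infty$ be the attracting and repelling fixed points, and put $Z^\pm=e^{-1}(\gamma^\pm)\subset\partial\overline P$. Since $e^+\ne e^-$ on $P$, the sets
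$$\{p\in\overline P: e^+(p),e^-(p)\in B\},$$
for small balls $B$ about $\gamma^+$, form a neighborhood basis of $Z^+$. So $Z^+$ is an attractor for $\gamma$ in $\overline P$. Likewise, $Z^-$ is a repeller.

Only finitely many components of $\partial\overline P-Z^-$ meet $Z^+$. In each, take the smallest interval containing its part of $Z^+$. This interval is compact, invariant under a power of $\gamma$, and attracted to $Z^+$. It is therefore contained in $Z^+$.

The symmetric argument applies to $Z^-$. Thus $Z^+$ and $Z^-$ each consist of the same finite number $q$ of points or arcs, alternating around the circle. The linking in (Q3) gives $q\ge2$.

Double $\overline P$ to a sphere. After passing to a power of $\gamma$, each of these $2q$ components has a disc neighborhood, containing no other fixed points, that is mapped into its interior by $\gamma$ or $\gamma^{-1}$. Each contributes index $1$. The remaining fixed set is compact and consists of two copies of the fixed set in $P$. The Lefschetz formula gives
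$$2=2q+2\operatorname{ind}(\gamma,P).$$
So the index is $1-q\ne0$. The same calculation applies to $\gamma^{-1}$. ∎

**Proof of Theorem A.** Let $\gamma$ represent a closed orbit of $\Psi$, and let $w$ be a primitive class over the interior of $\mathsf F$. We show that $w\cdot\gamma\ge0$.

By (Q3), an orbit of $X$ fellow travels the oriented axis of $\gamma$. It crosses walls only positively, so $[\Sigma]\cdot\gamma\ge0$.

Suppose $[\Sigma]\cdot\gamma=0$. Then this orbit crosses finitely many walls, so it has a forward ray in one lift of a guts piece. By quasiconvexity, a power of $\gamma$ is homotopic into the guts. Then $w\cdot\gamma=0$ by (Q4).

Suppose $[\Sigma]\cdot\gamma>0$, and replace $\gamma$ by the power in Lemma 8. Join $g_0$ to $g_w$ through straight gluings. Choose $\delta\le\delta_0$ small enough for Lemma 6 to apply to this path. First decrease $\delta_0$ to $\delta$, and then follow the path. This gives a uniformly quasigeodesic family $X_t$, $t\in[0,1]$, from $X$ to $X(g_w,\delta)$.

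The element $\gamma$ translates along an axis in the tree dual to $\Sigma$. Choose a wall $W$ on this axis. Define a partial map $\rho_t$ of $W$ by following $X_t$ forward to $\gamma W$ and then applying $\gamma^{-1}$. These maps are jointly continuous on an open subset of $[0,1]\times W$.

Their total fixed set is compact. Indeed, a fixed point lies on a $\gamma$-invariant uniform quasigeodesic. That orbit has bounded period and stays uniformly near the axis of $\gamma$ in $\mathbb H^3$. This axis leaves every bounded neighborhood of $W$ in both directions, so the fixed points lie in a bounded set. The bound on periods shows that a limit of fixed points is a fixed point. Consequently the total fixed point index of $\rho_t$ is independent of $t$.

Identify $W$ with its shadow in $P$. Then $\rho_0$ is a restriction of $\gamma^{-1}$ to an open set. Its domain contains every fixed point of $\gamma$, since a $\gamma$-invariant orbit crosses all the walls on the axis in the tree, in order. By Lemma 8, $\rho_0$ has nonzero index.

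Hence $\rho_1$ has a fixed point. So $X(g_w,\delta)$ has a closed orbit representing $\gamma$, and Lemma 7 gives $w\cdot\gamma\ge0$.

Thus $\mathcal C(\Psi)$ contains every primitive class over the interior of $\mathsf F$. Being a closed convex cone, it contains the cone over $\mathsf F$. By (Q5), the norm is linear on $\mathcal C(\Psi)$. The cone over a top-dimensional face is a maximal cone of linearity, so the two cones are equal. ∎
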